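\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\cM}{\mathcal{M}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\begin{document}

\title{Enumerating crystallographic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A crystallographic group of dimension $n$ is a discrete group of
isometries of $\R^n$ with compact quotient. Bieberbach proved that the
number $s(n)$ of isomorphism classes of these groups is finite.
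Schwarzenberger showed that $s(n)\geq 2^{(1-o(1))n^2}$, and conjectured
that this is the true rate of growth.

The paper proves that $\log_2 s(n)=n^2+O(n^{1.97})$. A crystallographic
group is rebuilt from a finite group of operators (its point group)
together with a lattice and a cocycle, and these data are counted using
the theory of finite linear groups. One step of the proof shows that a
rational representation of degree $n$ of any finite group contains at
most $2^{n^2+O(n)}$ isomorphism classes of invariant lattices.
\end{abstract}

\section{Introduction}
\label{sec:introduction}

The groups to be counted are the following.

\begin{definition}
A \emph{crystallographic group} of dimension $n$ is a discrete group
$\Gamma$ of isometries of $\R^n$ such that $\R^n/\Gamma$ is compact.
\end{definition}

\begin{definition}
The \emph{lattice} of $\Gamma$ is the subgroup $L$ of translations in
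$\Gamma$. The \emph{point group} of $\Gamma$ is the group $G$ of linear
parts of its elements.
\end{definition}

Bieberbach~\cite{Bieberbach} proved that $L\cong\Z^n$, that $G$ is
finite, and that two crystallographic groups are isomorphic exactly when
they are conjugate by an affine map. In dimension $1$ the examples are
$\Z$ and the infinite dihedral group, and in dimension $2$ they are the
wallpaper groups. Every finite subgroup $G$ of $\GL_n(\Z)$ gives an
example $\Z^n\rtimes G$. The torsion-free examples are the fundamental
groups of the compact flat Riemannian manifolds.

Write $s(n)$ for the number of isomorphism classes of crystallographic
groups of dimension $n$. The first part of Hilbert's eighteenth problem
asks whether $s(n)$ is finite, and Bieberbach showed that it is.
Schwarzenberger~\cite{Schwarzenberger} found about $2^{n^2}$ groups, and
conjectured that this is the true rate of growth of $s(n)$; see also
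Hiller's survey~\cite{Hiller}. We prove the conjecture in the following
form.

\begin{theorem}
\label{thm:main}
We have $\log_2 s(n)=n^2+O(n^{1.97})$.
\end{theorem}

Theorem~\ref{thm:main} combines Theorem~\ref{thm:lower}, which is
Schwarzenberger's, with Theorem~\ref{thm:upper}, which is new. The
statement is about $\log s(n)$, and we do not determine its second-order
term. The upper bound also applies to the number of compact flat
$n$-manifolds up to affine equivalence, and to the number of conjugacy
classes of finite subgroups of $\GL_n(\Z)$. Its proof depends on the
classification of finite simple groups.

Buser~\cite{Buser} proved that $s(n)\leq\exp\exp(4n^2)$. We know of no
earlier upper bound of the form $2^{O(n^2)}$, with any constant. In small
dimensions the exact values are known: they begin $2$, $17$, $219$,
$4783$, $222018$; see Brown et al.~\cite{Brown} and Plesken and
Schulz~\cite{PleskenSchulz}.

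Our starting point is Blackburn's enumeration of racks~\cite{Blackburn}.
He rebuilds a rack from its operator group and some equivariant data,
counts the groups using a theorem of Pyber~\cite{Pyber}, and then counts
the data for a fixed group. Here the point group takes the place of the
operator group, and the data are a lattice and a cocycle. As with racks,
where the sharp constant was later found by Ashford and
Riordan~\cite{AshfordRiordan}, multiplying the separate estimates loses
too much. Indeed, the family in Theorem~\ref{thm:lower} has a single point
group, whereas the diagonal matrices already contain $2^{(1/4+o(1))n^2}$
possible point groups. We therefore split the space into two parts. On one
part the point group has few composition factors, and Blackburn's order of
counting works. On the other part we count the group and the data
together. A related sharp result, which we do not use, is the theorem of
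Roney-Dougal and Tracey~\cite{RDT} that $\Sym(n)$ has
$2^{(1/16+o(1))n^2}$ subgroups.

The paper is organised as follows. Section~\ref{sec:structure} describes
how a crystallographic group is built, and finds the splitting just
mentioned. Section~\ref{sec:lower} recalls the lower bound.
Section~\ref{sec:cohomology} bounds some cohomology groups, and
Section~\ref{sec:lattices} bounds the number of invariant lattices. The
upper bound on $s(n)$ is proved in Section~\ref{sec:upper}.

\section{The structure of a crystallographic group}
\label{sec:structure}

Maps act on the right, logarithms are to base $2$, and implied constants
are absolute. Words such as `irreducible' and `isotypic' refer to
representations over $\Q$. An irreducible linear group is
\emph{primitive} if it does not permute the summands of any non-trivial
direct sum decomposition. We write $c(G)$ for the composition length of a
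finite group $G$.

A \emph{$G$-lattice} in a $\Q G$-module $V$ is a $G$-invariant subgroup
$X$ generated by a basis of $V$. We write $X^G$ for its fixed points,
$X_G$ for $X/[X,G]$, and $T(X)$ for the torus $(X\otimes\R)/X$. The
following description is due to Bieberbach and
Zassenhaus~\cite{Zassenhaus}; see~\cite{Hiller}.

\begin{theorem}
\label{thm:zassenhaus}
Let $L\cong\Z^n$ and let $G\leq\GL(L)$ be finite. Taking translation parts
modulo $L$ gives a bijection between the affine crystallographic groups
with lattice $L$ and point group $G$, and the cocycles $G\rightarrow T(L)$.
Moving the origin changes the cocycle by a coboundary. Two of these groups
are isomorphic if and only if their classes in the finite group
$H^1(G,T(L))$ lie in one orbit of the normaliser of $G$ in $\GL(L)$.
\end{theorem}

In particular, the origin can be chosen so that the group preserves
$L\otimes\Q$. We collect the other results we need from the literature.

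\begin{theorem}
\label{thm:quoted}
\begin{itemize}
\item[(a)] (Minkowski, Schur; see~\cite{Serre}.) A finite subgroup of
$\GL_m(\mathbb{C})$ with rational traces has order dividing
\[
\mu(m)=\prod_p p^{\sum_{i\geq0}\lfloor m/(p^i(p-1))\rfloor}.
\]
Here $\log\mu(m)=O(m\log 2m)$, only primes $p\leq m+1$ occur, and each
exponent is less than $2m$.
\item[(b)] (Roquette~\cite{Roquette}, Ford~\cite{Ford}.) The Schur indices
over $\Q$ of a finite nilpotent group are at most $2$, and are $1$ if its
order is odd. Each non-trivial irreducible rational representation of a
finite $p$-group is induced from the faithful irreducible representation,
of degree $p-1$, of a section of order $p$.
\item[(c)] (Kov\'acs and Praeger~\cite{KovacsPraeger}.) An abelian quotient
of a $p$-subgroup of $\Sym(m)$ has order at most $p^{m/p}$.
\item[(d)] (See~\cite{GPRV}.) A primitive permutation group of degree $m$
has composition length $O(\log m)$.
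\item[(e)] (Babai, Kantor and Lubotzky~\cite{BKL}.) A non-abelian finite
simple group $S$ has a Cayley graph of diameter $O(\log|S|)$ on at most
seven generators.
\item[(f)] (Pyber~\cite{Pyber}.) There are at most $2^{O(\log^3 m)}$ groups
of order $m$.
\item[(g)] (R\'onyai, Babai and Ganapathy~\cite{RBG}.) A list of $r$
polynomials of degree at most $d$ in $k$ variables over a field has at most
$\binom{rd+k}{k}$ zero-patterns. (A zero-pattern records which of the
polynomials vanish at a given point.)
\end{itemize}
\end{theorem}

The next lemma is a routine consequence of the classification.

\begin{lemma}
\label{lem:primitive}
Let $m\geq2$. A finite primitive subgroup of $\GL_m(\Q)$ has composition
length $O(\log^2m)$. There is a list of $2^{O(m\log^2m)}$ finite subgroups
of $\GL_m(\Q)$ such that every finite subgroup is conjugate into a member
of the list.
\end{lemma}
\begin{proof}
Let $G$ be primitive. By Clifford's theorem each normal subgroup is
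isotypic, so its absolutely irreducible constituents are faithful. In
particular, abelian normal subgroups are cyclic, of order at most $2m^2$.

Let $F$ be the Fitting subgroup of $G$. By a theorem of
P.~Hall~\cite[Theorem~5.4.9]{Gorenstein}, each Sylow subgroup of $F$ is a
central product of an extraspecial or trivial group with a cyclic,
dihedral, semidihedral or generalised quaternion group. As $F$ has a
faithful irreducible character of degree at most $m$, we get
$|F|=m^{O(1)}$, and so $|\Aut(F)|\leq m^{O(\log m)}$.

Let $E$ be the product of the components of $G$, so that $Z(E)\leq F$ and
$E/Z(E)$ is a product of simple groups $S_1,\ldots,S_k$. An absolutely
irreducible constituent of $E$ is a tensor product of $k$ non-linear
factors, so $k\leq\log m$. The outer automorphism group and the Schur
multiplier of $S_i$ have order $O(\log|S_i|)=O(m\log m)$. Hence
$|\Out(E)|\leq m^{O(\log m)}$. The kernel of
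$G\rightarrow\Out(E)\times\Aut(F)$ is $EZ(F)$, so
$|G:E|\leq m^{O(\log m)}$. Thus $c(G)=O(\log^2m)$.

There are at most two simple groups of each order, so there are
$2^{O(m\log^2m)}$ choices for the $S_i$. We next choose the central
subgroup of the universal cover that defines $E$, the group $G/E$, the map
$G/E\rightarrow\Out(E)$, and the extension. Each step has
$2^{O(\log^6m)}$ choices. For $G/E$ this is Theorem~\ref{thm:quoted}(f).
For the extension, $H^2(G/E,Z(E))$ is detected on Sylow subgroups, and
these have presentations with $O(\log^4m)$ relators. Finally, $G$ has at
most $|G|\leq\mu(m)$ irreducible representations. So there are
$2^{O(m\log^2m)}$ conjugacy classes of primitive groups.

Every finite subgroup of $\GL_m(\Q)$ is conjugate into a direct product of
wreath products $G_i\wr\Sym(k_i)$, with each $G_i$ primitive. These
products form the list.
\end{proof}

The following theorem provides the splitting. Its last step is a measuring
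argument in the style of Chermak and Delgado~\cite{ChermakDelgado}.

\begin{theorem}
\label{thm:structure}
Let $\dim V=n\geq2$, let $G\leq\GL(V)$ be finite, and let $y$ be a positive
integer. Then $G$ has a normal subgroup $B$ such that
\begin{itemize}
\item[(i)] $c(G/B)=O(n\log^2n/y)$;
\item[(ii)] every irreducible $B$-submodule of $V$ has dimension at most $y$;
\item[(iii)] $\dim V^H-\dim V^B\leq y\log|B:H|$ for all $H\leq B$.
\end{itemize}
\end{theorem}
\begin{proof}
Write $V$ as a direct sum of irreducible modules, and let $U$ be a summand
of dimension $m>y$. Choose a system of imprimitivity of $U$, possibly
$\{U\}$, with as many parts as possible subject to the parts having
dimension greater than $y$. There are $t\leq m/y$ parts, and $G$ induces on
them a permutation group of composition length at most $t\log t$.

There are two cases. The stabiliser of a part may act on it as a primitive
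linear group; then let $B_U$ be the kernel of $G$ on $U$. Otherwise the
stabiliser permutes primitively a decomposition of the part into smaller
subspaces, which have dimension at most $y$; then let $B_U$ be the kernel
of $G$ on the set of all translates of these subspaces. In both cases, the
subgroup fixing all $t$ parts is, modulo $B_U$, a subdirect product of $t$
normal subgroups of primitive groups. By Lemma~\ref{lem:primitive} and
Theorem~\ref{thm:quoted}(d), we have $c(G/B_U)=O(m\log^2n/y)$. So the
intersection $B_0$ of the groups $B_U$ satisfies (i) and~(ii). (If there is
no such summand $U$, take $B_0=G$.)

For $H\leq B_0$, put $\Psi(H)=\dim V^H-y\log|B_0:H|$. For subgroups $H$ and
$H'$ we have $V^{H\cap H'}\supseteq V^H+V^{H'}$ and
$V^{\langle H,H'\rangle}=V^H\cap V^{H'}$, and also
$|H\cap H'|\,|\langle H,H'\rangle|\geq|H|\,|H'|$. Hence
\[
\Psi(H\cap H')+\Psi(\langle H,H'\rangle)\geq\Psi(H)+\Psi(H').
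\]
So the intersection $B$ of all subgroups maximising $\Psi$ also maximises
$\Psi$, and it is normal in $G$. This gives (iii). Since
$\Psi(B)\geq\Psi(B_0)\geq0$, we have $\log|B_0:B|\leq n/y$, and so $B$
inherits (i) and (ii) from $B_0$.
\end{proof}

\section{A lower bound}
\label{sec:lower}

\begin{theorem}[Schwarzenberger]
\label{thm:lower}
We have $s(n)\geq2^{n^2-O(n\log n)}$.
\end{theorem}
\begin{proof}
Let $(e_{ik})$ be an $n\times n$ matrix of zeros and ones with zero
diagonal. Let $\gamma_i$ negate the $i$th coordinate of $\R^n$, and add
$e_{ik}/2$ to the $k$th coordinate for each $k\neq i$. Squares and
commutators of the $\gamma_i$ are translations in $\Z^n$. So $\Z^n$ and the
$\gamma_i$ generate a crystallographic group with lattice $\Z^n$, whose
point group $G$ consists of all diagonal matrices with entries $\pm1$.

Moving the origin does not change the amount by which $\gamma_i$ shifts the
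$k$th coordinate, for $k\neq i$. So the $2^{n(n-1)}$ matrices give distinct
classes in $H^1(G,T(\Z^n))$. The normaliser of $G$ in $\GL_n(\Z)$ has order
$2^nn!$, and the result follows from Theorem~\ref{thm:zassenhaus}.
\end{proof}

We remark that the same matrices, and an elementary abelian $2$-group, also
give the lower bound for racks in~\cite{Blackburn}.

\section{Some bounds on cohomology}
\label{sec:cohomology}

The first two lemmas use packing arguments of Minkowski's type. Given a
$G$-lattice $X$, fix an invariant inner product. The \emph{cell} of $X$ is
the set of points of $X\otimes\R$ strictly closer to $0$ than to any other
point of $X$. The cell is convex, symmetric and $G$-invariant. It embeds in
$T(X)$, and its image has full measure.

\begin{lemma}
\label{lem:cell}
Let $G$ be finite, and let $X$ be a $G$-lattice of rank $m$. Then
$H^1(G,X)$ is isomorphic to the group of components of $T(X)^G$, and has
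order at most $2^m$.
\end{lemma}
\begin{proof}
The isomorphism comes from the long exact sequence. Let $C$ be the cell. If
$x\in C$ maps into $T(X)^G$, then $x$ and $xg$ are points of $C$ with the
same image, so $xg=x$ for all $g\in G$. Thus $x$ maps into the identity
component of $T(X)^G$. It follows that the translates of $\frac12C$ by
representatives of the components are disjoint in $T(X)$. Now compare
volumes.
\end{proof}

When $X^G=0$, the group $X_G$ is dual to the finite group $T(X^*)^G$, where
$X^*$ is the dual lattice. So in this case $|X_G|=|H^1(G,X^*)|\leq2^m$.

\begin{lemma}
\label{lem:short}
Let $n\geq2$, and let $Q$ be a section of a finite subgroup of $\GL_n(\Q)$.
If $X$ is a $Q$-lattice of rank $h$, then
$\log|H^1(Q,T(X))|=O(c(Q)h\log n)$.
\end{lemma}
\begin{proof}
Put $T=T(X)$. Let $N$ be a maximal normal subgroup of $Q$, and let $S=Q/N$.
By inflation and restriction, and induction on $c(Q)$, it is enough to show
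that $\log|H^1(S,T^N)|=O(h\log n)$.

If $S$ has prime order $p$, then $p\leq n+1$. The group $H^1(S,T^N)$ has
exponent dividing $p$ and is a quotient of a closed subgroup of $T$, so its
order is at most $p^h$.

Otherwise, choose seven generators for $S$ giving diameter $d=O(n\log n)$.
Then $S$ is defined by relators of length at most $2d+1$. The component
group of $T^N$ has order at most $2^h$, so it contributes a factor of at
most $2^{7h}$. The identity component is $T(X^N)$; let $C$ be the cell of
$X^N$. Suppose that a cocycle $S\rightarrow T(X^N)$ takes values in
$C/(2d+1)$ on the generators. Lift these values to $X^N\otimes\R$. The
lifted cocycle on the free group sends each defining relator into
$C\cap X^N=\{0\}$. So it is a cocycle on $S$ with values in a real vector
space, and hence a coboundary. Packing translates of $(C/(4d+2))^7$ into
$T(X^N)^7$ now gives $|H^1(S,T(X^N))|\leq(4d+2)^{7h}$.
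\end{proof}

For $p$-groups we need more precise bounds. Given a prime $p$ and a
rational vector space $V$, write $V_p=V\otimes\Q_p$ and
$b(V)=\dim V/(p-1)$.

\begin{lemma}
\label{lem:pgroup}
Let $P$ be a finite $p$-group, let $V$ and $V'$ be $\Q P$-modules, and let
$X$ and $X'$ be $\Z_pP$-lattices in $V_p$ and $V'_p$.
\begin{itemize}
\item[(i)] We have $|H^1(P,X)|\leq p^{b(V)}$. If $V^P=0$ then
$|X_P|\leq p^{b(V)}$.
\item[(ii)] If $V$ and $V'$ are irreducible and non-trivial, then
$|\Ext^1(X,X')|\leq p^{b(V)b(V')}$.
\end{itemize}
\end{lemma}
\begin{proof}
For a lattice $Y$, the group $H^1(P,Y)$ depends only on the image of $P$ in
$\GL(Y)$. Suppose that $z\in P$ acts as a central element of order $p$ of
this image, fixing no non-zero vector. Then $1-z$ is injective on $Y$ and
annihilates $H^1(P,Y)$, so
\begin{equation}
\label{eq:central}
H^1(P,Y)\cong(Y/Y(1-z))^P.
\end{equation}
If $V$ is irreducible and non-trivial, then such an element $z$ exists for
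$X$, and $|X:X(1-z)|=p^{b(V)}$. If $V$ is trivial then $H^1(P,X)=0$. So (i)
follows by filtering $X$, and by duality.

For (ii), put $Y=\Hom(X,X')$, so that $\Ext^1(X,X')=H^1(P,Y)$. Suppose that
the kernel of $P$ on $V$ acts non-trivially on $V'$. Then it contains an
element $z$ that acts on $V'$ as a central element of order $p$. By
\eqref{eq:central}, $H^1(P,Y)\cong\Hom_P(X,X'/X'(1-z))$. The module
$X'/X'(1-z)$ has $b(V')$ composition factors, all trivial, and each
contributes a factor of at most $|X_P|\leq p^{b(V)}$. The case with $V$ and
$V'$ interchanged follows by duality.

So we may assume that $P$ is faithful on both modules. Let $Z$ be its
central subgroup of order $p$. As $Z$-modules, $X$, $X'$ and every
extension of one by the other are free over $\Z_p[\zeta_p]$. Hence
$H^1(Z,Y)=0$, and $H^1(P,Y)=H^1(P/Z,Y^Z)$. The lattice $Y^Z$ has rank
$(p-1)b(V)b(V')$, so (i) applies.
\end{proof}

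\begin{lemma}
\label{lem:denominator}
For $n,y\geq2$ there is a positive integer $e_0$, with
$\log e_0=O(y^2\log n)$, that has the following property. Let
$B\leq\GL(V)$ be finite, where $\dim V\leq n$ and all irreducible
submodules have dimension at most $y$. Let $\varepsilon$ be the projection
onto an isotypic component $V_1$. Then $e_0L\varepsilon\subseteq L$ for
every $B$-lattice $L$ in $V$.
\end{lemma}
\begin{proof}
Put $L_1=L\cap V_1$ and $X=\Hom(L/L_1,L_1)$. If $e_0$ annihilates
$H^1(B,X)$, then multiplication by $e_0$ on $L_1$ extends to a
$B$-homomorphism $L\rightarrow L_1$, which must be $e_0\varepsilon$.

Let $P$ be a Sylow $p$-subgroup of $B$. If $P\neq1$ then $p\leq y+1$. The
$p$-part of $H^1(B,X)$ embeds in $H^1(P,X)$, which embeds in
$H^1(P,X')\cong T(X')^P$, where $X'=X/X^P$. By
Theorem~\ref{thm:quoted}(a), the lower exponent-$p$ central series of $P$
has at most $2y$ non-trivial terms.

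Consider an irreducible constituent of $X'\otimes\Q$; there are at most
$n^2$ of them. The last term of the series that acts non-trivially on it
acts as a central group of order $p$. For at least half of the elements $z$
of that term, $1+z+\cdots+z^{p-1}$ annihilates the constituent. Choosing
$O(\log n)$ elements from each term at random, we obtain a product of
$O(y\log n)$ such sums that annihilates every constituent. This product
annihilates $T(X')$, and it acts on $T(X')^P$ as multiplication by
$p^{O(y\log n)}$. The lemma follows on taking the product over all primes
$p\leq y+1$.
\end{proof}

The constant in Theorem~\ref{thm:main} comes from
Theorem~\ref{thm:centre} below. We first deal with nilpotent groups.

\begin{lemma}
\label{lem:nilpotent}
Let $H$ be a finite nilpotent irreducible subgroup of $\GL_m(\Q)$. Then
every abelian section of $H$ has order at most $2^m$, unless $m=2$ and $H$
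is cyclic of order $6$.
\end{lemma}
\begin{proof}
If $H$ is a $p$-group, then by Theorem~\ref{thm:quoted}(b) it embeds in
$\Sym(pm/(p-1))$. So its abelian sections have order at most
$p^{m/(p-1)}\leq2^m$, by Theorem~\ref{thm:quoted}(c).

Otherwise write $H=H_1\times P$, where $P$ is the Sylow subgroup for the
largest prime $p$, and use induction on $|H|$. Both factors are isotypic.
Let $k$ be the dimension of an irreducible $P$-submodule, and put $m=kd$.
The abelian sections of $P$ have order at most $p^{k/(p-1)}\leq3^{k/2}$.
The endomorphism ring of an irreducible $P$-submodule is a subfield $F$ of
a $p$-power cyclotomic field, and $H_1\leq\GL_d(F)$. As $|H_1|$ is prime to
$p$, this representation of $H_1$ has rational traces.

If $d=1$ then $|H_1|=2$, and $2p^{k/(p-1)}\leq2^k$ unless $k=2$. This gives
the stated exception. Now let $d\geq2$. Schur indices are at most $2$, so
$H_1$ has a faithful irreducible rational representation of degree at most
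$2d$. By induction its abelian sections have order at most $4^d$. If
$k\geq4$ then $4^d3^{k/2}\leq2^{kd}$, as required.

If $k=2$, then $|P|=3$ and $H_1$ is a $2$-group of order at most
$2^{2d-1}$, by Theorem~\ref{thm:quoted}(a). If $H_1$ is abelian then it is
cyclic, of order at most $2d$. So in any case its abelian sections have
order at most $2^{2d-2}$, and $3\cdot2^{2d-2}<2^m$.
\end{proof}

\begin{theorem}
\label{thm:centre}
Let $K$ be a crystallographic group of dimension $m$ whose point group
fixes no non-zero vector. Then $|K:[K,K]|\leq4^m$, and the centre of every
finite quotient of $K$ has order at most $4^m$.
\end{theorem}
\begin{proof}
It is enough to show that $|Z:[Z,K]|\leq4^m$ whenever $Z$ is a normal
subgroup of finite index in $K$. Let $G$ be the point group of $K$. Let $M$
and $X$ be the point group and the lattice of $Z$, and put $V=X\otimes\Q$.
Then $|Z:[Z,K]|\leq|M:[M,G]|\,|X_G|$. We prove that
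\begin{equation}
\label{eq:four}
|M:[M,G]|\,|X_G|\leq4^m
\end{equation}
for all finite $G\leq\GL(V)$ with $V^G=0$, all normal subgroups $M$ of $G$,
and all $G$-lattices $X$ in $V$.

Write $V$ as a direct sum of irreducible modules. Filter $X$ by its
intersections with the partial sums, and filter $M$ by its kernels on them.
Each factor on the left of~\eqref{eq:four} is at most the product of the
corresponding factors for the summands. So we may assume that $V$ is
irreducible.

Let $H$ be a minimal supplement to $[M,M]$ in $M$. Then $H\cap[M,M]$ lies
in the Frattini subgroup of $H$, so $H$ is nilpotent, and
$|M:[M,G]|\leq|H:[H,H]|$. Decompose $V$ into irreducible $H$-modules.
Suppose that $H$ acts on exactly $a$ of them as a cyclic group of order
$6$, and let $H_0\leq(\Z/6\Z)^a$ be the kernel of $H$ on the others. By
Lemma~\ref{lem:nilpotent},
\[
|M:[M,G]|\leq2^{m-2a}|H_0|.
\]
If $|H_0|\leq4^a$, then~\eqref{eq:four} follows because $|X_G|\leq2^m$.

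Suppose that $|H_0|>4^a$. The displayed bound is still at most $4^m$, so it
suffices to show that $X_G=0$. The translates of $\{0,1\}^a$ by $H_0$
cannot be disjoint, so $H_0$ has a non-zero element in $\{0,\pm1\}^a$. This
is an element $g\neq1$ of $G$ whose eigenvalues lie in
$\{1,e^{\pm\pi i/3}\}$. Consequently $(1-g)g$ is the orthogonal projection
onto $(V^g)^\perp$.

Suppose that $T(X^*)^G$ has a non-zero point, and let $S$ be the set of its
shortest lifts. The point has finite order, so $S$ is a $G$-invariant
subset of $V$, and hence $S$ spans $V$. If $x\in S$, then $x'=x(1-g)g$ lies
in $X^*$. So $x-x'$ is another lift, of squared length $|x|^2-|x'|^2$, and
therefore $x'=0$. Thus $S\subseteq V^g\neq V$, a contradiction. Hence
$T(X^*)^G=0$, and $X_G=0$.
\end{proof}

\section{The number of lattices}
\label{sec:lattices}

The goal of this section is a quantitative form of the
Jordan--Zassenhaus theorem that is uniform in the group.

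\begin{theorem}
\label{thm:lattices}
Let $G$ be a finite group, and let $V$ be a $\Q G$-module of dimension $h$.
There are at most $2^{h^2+O(h)}$ isomorphism classes of $G$-lattices in $V$.
\end{theorem}

We begin with some standard facts. Let $G$ act faithfully and irreducibly
on $V$, and let $P$ be a Sylow $p$-subgroup of $G$. Put $m=\dim V$,
$D=\End_G(V)$ and $\delta=\dim D$. Let $\cM$ be a maximal order containing
the image of $\Z_pG$ in the algebra that it spans. Then
\begin{equation}
\label{eq:conductor}
|P|L\cM\subseteq L\subseteq L\cM
\end{equation}
for every $\Z_pG$-lattice $L$ in $V_p$, and all $\cM$-lattices in $V_p$ are
isomorphic; see Reiner~\cite[Sections~18 and~41]{Reiner}.

An absolutely irreducible constituent of $V$ is faithful. If it has degree
$d$ and Schur index $\sigma$, then $\delta d=\sigma m$ and
$\sigma^2\leq\delta\leq m$. The group $P$ is monomial in this
representation, and its elements have order at most $2m$, so
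$|P|\leq(2m)^dd!$. Therefore
\begin{equation}
\label{eq:endo}
\delta\log|P|=O(\sigma m\log2m),
\end{equation}
where $\sigma\leq\sqrt m$ in general, and $\sigma\leq2$ when $G=P$.

\begin{lemma}
\label{lem:local}
Let $P$ be a finite $p$-group, and let $V$ be a $\Q P$-module of dimension
$m$. The number of isomorphism classes of $\Z_pP$-lattices in $V_p$ is at
most $2^{c_pm^2+O(m^{3/2}\log2m)}$, where
\[
c_p=\frac{3\log p}{4p(p-1)-2}.
\]
\end{lemma}
\begin{proof}
Suppose first that $V^P=0$. We show by induction on $m$ that there are at
most $p^{b(V)^2/2}\,2^{Cm^{3/2}\log2m}$ classes, for a suitable absolute
constant $C$.

Let $V$ be a sum of several irreducible modules $V_i$. A lattice in $V_p$
has a filtration whose quotients are lattices in the $(V_i)_p$. By
Lemma~\ref{lem:pgroup}(ii), at most $\prod_{i<k}p^{b(V_i)b(V_k)}$ classes
have given quotients. So the bound for the $V_i$ implies the bound for $V$.

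Now let $V$ be irreducible, and assume that $P$ is faithful. If $m=p-1$
there is one class. Otherwise $p\leq\sqrt{2m}$. By
Theorem~\ref{thm:quoted}(b), there is a subgroup $P_0$ of index $p$ for
which $V$ is a sum of $p$ non-trivial irreducible modules of dimension
$m/p$. By induction and the previous paragraph, the number of classes of
$\Z_pP_0$-lattices is at most
$p^{b(V)^2/2}\,2^{(C/\sqrt2)m^{3/2}\log2m}$.

Fix an $\cM$-lattice $M$. By~\eqref{eq:conductor}, each $\Z_pP$-lattice is
isomorphic to a lattice $L$ between $|P|M$ and $M$. If $L$ is
$P_0$-isomorphic to a given lattice $L_0$, then $L=L_0u+|P|M$ for some
$u\in\Hom_{P_0}(L_0,M)$, and only $u$ modulo $|P|$ matters. This module of
homomorphisms has rank at most $p\delta$, by Frobenius reciprocity. So
there are at most $|P|^{p\delta}=2^{O(m^{3/2}\log2m)}$ such lattices $L$,
by~\eqref{eq:endo}. This completes the induction when $C$ is large enough.

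In general, put $a=\dim V^P$ and $b=b(V/V^P)$. A lattice $L$ is an
extension of $X=L/L^P$ by $\Z_p^a$, and
$\Ext^1(X,\Z_p^a)\cong\Hom(X_P,(\Q_p/\Z_p)^a)$. Up to the action of
$\GL_a(\Z_p)$, such a homomorphism is determined by its kernel. Dually, it
is determined by a subgroup of some rank $r\leq a$ in a group of order
$|X_P|\leq p^b$. A subgroup of rank $r$ has at least
$|\GL_r(p)|\geq p^{r^2}/4$ generating $r$-tuples, so there are at most
$4p^{r(b-r)}$ such subgroups. Finally, the maximum of $b^2/2+r(b-r)$ over
real $b,r\geq0$ with $(p-1)b+r\leq m$ is $3m^2/(4p(p-1)-2)$.
\end{proof}

We have $c_2=\frac12$, and $c_p\leq\frac{9}{11}\frac{\log p}{p(p-1)}$ for
odd $p$. The constant $\sum_p\ln p/(p(p-1))$, familiar from Mertens'
theorem, is $0.7553\ldots$. Hence
\begin{equation}
\label{eq:sum}
\sum_pc_p\leq\frac12+\frac{9}{11}\left(\frac{0.756}{\ln2}-\frac12\right)<0.99.
\end{equation}

The next lemma passes from the local to the global problem, without using
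class numbers.

\begin{lemma}
\label{lem:sandwich}
Let $V$ be an irreducible $\Q G$-module of dimension $m$. There is a list
of $2^{O(m\log2m)}$ pairs of $G$-lattices $L^-\subseteq L^+$ in $V$, each
with $|L^+:L^-|\leq m^m$, such that every $G$-lattice in $V$ is isomorphic
to one lying between the members of some pair.
\end{lemma}
\begin{proof}
Fix a rational invariant inner product. Given $L$, let $v$ and $w$ be
shortest non-zero vectors of $L$ and $L^*$. Minkowski's theorem gives
$|v|\,|w|\leq m$. Put $L^-=v\Z G$ and $L^+=(w\Z G)^*$, so that
$L^-\subseteq L\subseteq L^+$. The orbits of $v$ and $w$ contain bases of
$V$, so Hadamard's inequality gives $|L^+:L^-|\leq m^m$.

The function $\phi(g)=\langle vg,w\rangle$ takes integer values in
$[-m,m]$. Extend it linearly to $\Q G$. It determines the pair $(L^-,L^+)$
up to a $G$-automorphism of $V$. Indeed, for $x\in\Q G$ we have $vx=0$
exactly when $\phi(xg)=0$ for all $g\in G$, and $vx\in L^+$ exactly when
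$\phi(xg)\in\Z$ for all $g\in G$.

Fix at most $m^2$ elements $g_i$ that span the image of $\Q G$. Then $\phi$
is determined by the zero-pattern of the polynomials
$\langle vg_i,w\rangle-k$, for integers $k\in[-m,m]$. These are $O(m^3)$
quadratic polynomials in the $2m$ coordinates of $v$ and $w$. The lemma
follows from Theorem~\ref{thm:quoted}(g).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lattices}]
Suppose first that $V$ is faithful and irreducible, of dimension $m\geq2$.
Fix a pair $L^-\subseteq L^+$ from Lemma~\ref{lem:sandwich}, and let the
$p$-part of $|L^+:L^-|$ be $2^{\ell_p}$. So $\sum_p\ell_p\leq m\log m$. A
lattice between $L^-$ and $L^+$ is determined by its completions, and there
are at most $2^{\ell_p^2}$ choices for the completion at $p$. So the primes
with $\ell_p\leq m^{0.9}$ contribute a factor of at most
$2^{m^{1.9}\log m}$ in total. At most $m^{0.1}\log m$ primes remain. Let
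$p$ be one of them, let $P$ be a Sylow $p$-subgroup of $G$, and complete
all lattices at $p$.

We first count isomorphism classes. A $\Z_pG$-lattice $L$ in $V_p$ is a
direct summand of the module induced from its restriction to $P$. By
Frobenius reciprocity, at most $\dim\End_P(V)\leq m^2$ summands in a
decomposition of this induced module have a non-zero homomorphism to $V_p$.
Also, $L$ has at most $\delta$ indecomposable summands. By the
Krull--Schmidt theorem, the restriction of $L$ to $P$ leaves at most
$(m^2+1)^\delta$ possibilities for the class of $L$.

Next we count the lattices between $L^-$ and $L^+$ that are isomorphic to a
given lattice $L_0$. Each has the form $L_0u+L^-$ with
$u\in\Hom_G(L_0,L^+)$. So their number is at most the index of
$\Hom_G(L_0,L^-)$ in $\Hom_G(L_0,L^+)$. By~\eqref{eq:conductor}, this index
is at most
\[
|P|^\delta\,|\Hom_G(L_0\cM,L^+\cM):\Hom_G(L_0\cM,L^-\cM)|.
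\]
Now $L^-\cM=L^+\cM u'$ for some unit $u'$ of $D_p$, and $V_p$ is free of
rank $m/\delta$ over $D_p$. Comparing determinants of $u'$, we see that the
last index is
\[
|L^+\cM:L^-\cM|^{\delta/m}\leq|P|^\delta2^{\ell_p}.
\]

By Lemma~\ref{lem:local} and~\eqref{eq:endo}, there are therefore at most
$2^{c_pm^2+O(m^{3/2}\log m)}$ choices for the completion at $p$. Using
\eqref{eq:sum}, the number of classes of $G$-lattices in $V$ is at most
\[
2^{0.99m^2+O(m^{1.9}\log m)}\leq2^{m^2+O(1)}.
\]
The final bound is trivial when $m=1$.

In general, let $V$ have irreducible summands of dimensions $m_i$, and
filter each lattice accordingly. For quotients $X_i$ and $X_k$,
Lemma~\ref{lem:cell} applied to $\Hom(X_k,X_i)$ gives
$|\Ext^1(X_k,X_i)|\leq2^{m_im_k}$. So the logarithm of the number of
classes is at most $\sum_im_i^2+\sum_{i<k}m_im_k+O(h)\leq h^2+O(h)$.
\end{proof}

\section{An upper bound}
\label{sec:upper}

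We can now turn to the main estimate.

\begin{theorem}
\label{thm:upper}
We have $s(n)\leq2^{n^2+O(n^{59/30}\log^3n)}$.
\end{theorem}

Together with Theorem~\ref{thm:lower}, this gives Theorem~\ref{thm:main}.
For the rest of the paper $n$ is sufficiently large, and
$y=\lfloor n^{1/30}\rfloor$. We need two more lemmas, the first of which is
well known.

\begin{lemma}
\label{lem:random}
Let $\Delta$ be a subgroup of index at most $2^r$ in a finite group $H$.
Then $\Delta$ and $k$ independent uniformly random elements generate $H$
with probability at least $1-2^{r-k}$.
\end{lemma}
\begin{proof}
Suppose that the subgroup generated so far has index $q$. The next element
lies in it with probability $1/q$, and otherwise the index is at least
halved. So the expected value of the index minus $1$ is at least halved at
each step. Now apply Markov's inequality.
\end{proof}

The second lemma counts groups and cocycles together. A few elements of the
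group are used to confine all the others to a small set, in the manner of
Kleitman and Winston~\cite{KleitmanWinston}.

\begin{lemma}
\label{lem:subdirect}
Let $K_1,\ldots,K_t$ be crystallographic groups of dimensions
$m_i\leq y^3$, and suppose that $j=\sum_im_i\leq n$. Let $N_i$ be a normal
subgroup of $K_i$ with $\log|K_i:N_i|\leq m_iy^3$. Consider the groups $K$
between $\prod_iN_i$ and $\prod_iK_i$ with the following property:
\begin{itemize}
\item[$(*)$] for every subgroup $H$ of finite index in $K$, the fixed space
of the point group of $H$ has dimension at most $y\log|K:H|$.
\end{itemize}
There are at most $2^{j^2+O(n^2/y)}$ such groups $K$.
\end{lemma}
\begin{proof}
We work in $A=\prod_iK_i/N_i$, identifying subgroups of $A$ with their
preimages. Write $\pi_i$ for the projection onto the $i$th factor. Put
\[
\ell=ny^3,\qquad\beta=y^6,\qquad\lambda=y^{11},\qquad\tau=y^7.
\]
Then $\log|A|\leq\ell$ and $\log|A\pi_i|\leq\beta$.

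\emph{Step 1: a subgroup with stable projections.} Choose $H\leq K$ to
minimise $\sum_i\log|H\pi_i|+\lambda\log|K:H|$. Then
$\log|K:H|\leq\ell/\lambda=n/y^8$. So $K$ is generated by $H$ and at most
$n/y^8$ further elements, and each $H$ arises from at most $2^{n^2/y^5}$
groups $K$. It remains to count the groups $H$. By minimality,
\begin{equation}
\label{eq:stable}
|\{i:H'\pi_i\neq H\pi_i\}|\leq\lambda\log|H:H'|
\quad\text{for all }H'\leq H.
\end{equation}
Call $i$ \emph{bad} if the point group of $H\pi_i$ fixes a non-zero vector.
By $(*)$, at most $n/y^7$ indices are bad.

\emph{Step 2: a subgroup with few generators.} Put $u=\lambda\tau+1$. By
Lemma~\ref{lem:random}, some $2u\beta$ elements of $H$ generate a subgroup
with the same projection as $H$ onto every set of at most $u$ factors. Keep
adjoining elements of $H$, as long as we can multiply the order by more
than $2^\tau$. We obtain a subgroup $\Delta$ such that
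\begin{equation}
\label{eq:slow}
|\langle\Delta,x\rangle:\Delta|\leq2^\tau\quad\text{for all }x\in H.
\end{equation}
It has at most $2u\beta+\ell/\tau=O(n/y^4)$ generators, so there are
$2^{O(n^2/y)}$ possibilities for $\Delta$. Note that $\Delta\pi_i=H\pi_i$
for all $i$.

Let $\Delta'\leq\Delta$ have index at most $2^\tau$. We claim that
$\Delta'\pi_i=\Delta\pi_i$ for all but at most $\lambda\tau$ indices $i$.
If not, let $\pi$ be the projection onto $u$ factors where equality fails,
and put $H'=\{x\in H:x\pi\in\Delta'\pi\}$. Since $H\pi=\Delta\pi$, we have
$|H:H'|\leq2^\tau$. This contradicts~\eqref{eq:stable}.

\emph{Step 3: a small set containing $H$.} For $x\in A$, put
$\Delta_x=\{d\in\Delta:x^{-1}dx\in\Delta\}$. Define
\[
Y=\Bigl\{x\in\prod_i\Delta\pi_i:|\Delta:\Delta_x|\leq2^\tau\Bigr\}.
\]
The set $Y$ depends only on $\Delta$, and it contains $H$
by~\eqref{eq:slow}. We show that
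\begin{equation}
\label{eq:container}
\log(|Y|/|\Delta|)\leq2j+O(n/y).
\end{equation}

Choose $d_1,\ldots,d_{2\beta}\in\Delta$ at random. Fix $x\in Y$. By
Lemma~\ref{lem:random}, with probability at least $2^{-2\beta\tau-1}$ all
the $d_k$ lie in $\Delta_x$ and their projections generate $\Delta_x\pi_i$
for every $i$. So we can fix a tuple $(d_k)$ that has this property for at
least $2^{-2\beta\tau-1}|Y|$ elements $x\in Y$. Call $i$ \emph{exceptional}
if the elements $d_k\pi_i$ do not generate $\Delta\pi_i$. By the claim in
Step~2, at most $\lambda\tau$ indices are exceptional.

Let $R_i$ be the image under $\pi_i$ of the subgroup of elements of
$\Delta$ whose first $i-1$ coordinates are trivial. Then $R_i$ is normal in
$\Delta\pi_i$, and $\prod_i|R_i|=|\Delta|$. We count the elements
$x\in\prod_i\Delta\pi_i$ such that $x^{-1}d_kx\in\Delta$ for all $k$, one
coordinate at a time. The first $i-1$ coordinates of $x$ determine those of
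$x^{-1}d_kx$. Since this element lies in $\Delta$, they also determine its
$i$th coordinate modulo $R_i$. So, modulo $R_i$, the possible values of
$x\pi_i$ lie in one coset of the centraliser of the elements $d_k\pi_i$.

If $i$ is not exceptional, this centraliser is the centre of
$\Delta\pi_i/R_i$. If in addition $i$ is not bad, then
Theorem~\ref{thm:centre} leaves at most $4^{m_i}|R_i|$ values for $x\pi_i$.
For any other index there are at most $2^\beta$ values. Hence
\[
\log(|Y|/|\Delta|)\leq2\beta\tau+1+2j+\beta(\lambda\tau+n/y^7),
\]
and~\eqref{eq:container} follows.

\emph{Step 4: the groups $H$.} Fix $\Delta$, and put
$a=\log(|Y|/|\Delta|)$. Suppose that $|H:\Delta|=2^r$, where $r$ is real,
and put $k=\lceil r\rceil+1$. By Lemma~\ref{lem:random}, at least $|H|^k/2$
tuples in $Y^k$ generate $H$ together with $\Delta$. So the number of
groups $H$ with this index is at most
\[
2(|Y|/|H|)^k\leq2^{1+(r+2)(a-r)}\leq2^{1+(a+2)^2/4}.
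\]
There are at most $2^a$ possible indices. By~\eqref{eq:container}, the
total is at most $2^{j^2+O(n^2/y)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $\Gamma$ be a crystallographic group of dimension $n$, with lattice $L$
and point group $G$, and put $V=L\otimes\Q$. Choose $B$ as in
Theorem~\ref{thm:structure}. Then $V=U\oplus W$, where $U=V^B$ and
$W=[V,B]$ are $G$-submodules. Fix their dimensions $h$ and $j$; there are
$n+1$ possibilities.

To each element of $\Gamma$ assign the pair consisting of its affine action
on $W\otimes\R$ and its linear part on $U$. This is a homomorphism with
kernel $L\cap U$. Let $\overline\Gamma$ be its image, and let
$K\leq\overline\Gamma$ be the image of the preimage of $B$. Then $K$ is a
crystallographic group on $W\otimes\R$ with point group $B$, and
$\overline\Gamma/K\cong G/B$. We choose coordinates, and then count $K$,
$\overline\Gamma$ and $\Gamma$ in turn.

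\emph{Coordinates.} Let $V_1,\ldots,V_t$ be the $B$-isotypic components of
$W$, with dimensions $m_i$. Apply Theorem~\ref{thm:structure}(iii) to the
kernel of $B$ on $V_i$. This gives $m_i\leq y\log\mu(y)\leq y^3$. Let $K_i$
be the group induced by $K$ on $V_i\otimes\R$. For a suitable origin it is
a finitely generated group of rational affine maps with finite point group,
and it contains a lattice. So it is crystallographic; let $L_i$ be its
lattice.

The group $G$ permutes the lattices $L_i$. So we may choose their bases in
such a way that $G$ acts on $\bigoplus_iL_i$ inside a direct product of
wreath products $G_i\wr\Sym(k_i)$, one for each orbit. Here $G_i$ is taken
from a fixed set of representatives for the conjugacy classes of finite
subgroups of $\GL_{m_i}(\Z)$. By Lemma~\ref{lem:primitive},
Theorem~\ref{thm:quoted}(a) and Theorem~\ref{thm:lattices}, there are
$2^{O(m_i^3)}$ choices for $G_i$.

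After moving the origin in each $V_i\otimes\R$, the group $K_i$ is
determined by its point group, which is a subgroup of the relevant wreath
factor, and by a cohomology class. By Lemma~\ref{lem:short}, there are
$2^{O(m_i^3)}$ choices for these. We also choose a basis of $U$ so that $G$
acts on $U$ inside a member of the list in Lemma~\ref{lem:primitive} (or
inside $\{\pm1\}$, if $h=1$). So, at the cost of a factor $2^{O(ny^6)}$, we
may fix the groups $K_i$ and a finite subgroup $\widehat G$ of $\GL_n(\Q)$
that contains $G$.

\emph{The group $K$.} Let $L_K$ be the lattice of $K$. The exponent of $B$
divides $\mu(y)$. So if $\gamma\in K$ induces the translation $x\in L_i$ on
$V_i\otimes\R$, then $\gamma^{\mu(y)}$ is an element of $L_K$ with $i$th
component $\mu(y)x$. By Lemma~\ref{lem:denominator}, $K$ therefore contains
$N_i=e_0\mu(y)L_i$. We have $\log|K_i:N_i|=O(m_iy^2\log n)$, which is at
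most $m_iy^3$. Property $(*)$ follows from
Theorem~\ref{thm:structure}(iii). By Lemma~\ref{lem:subdirect}, there are
at most $2^{j^2+O(n^2/y)}$ choices for $K$.

\emph{The group $\overline\Gamma$.} By Theorem~\ref{thm:structure}(i) and
Theorem~\ref{thm:quoted}(e), the group $\overline\Gamma$ is generated by
$K$ and $O(n\log^2n/y)$ further elements, each of which normalises $K$. The
linear part of such an element lies in $\widehat G$, so there are at most
$\mu(n)$ choices for it. Two elements that normalise $K$ and have the same
linear part differ by a translation of $W\otimes\R$ whose image lies in
$T(L_K)^B$. As $W^B=0$, this group has order at most $2^j$ by
Lemma~\ref{lem:cell}. So there are at most $2^{O(n^2\log^3n/y)}$ choices
for $\overline\Gamma$, once $K$ is fixed.

\emph{The group $\Gamma$.} The group $\overline\Gamma$ determines $G$ and
its action on $U$. Conjugating $\Gamma$ by a $G$-automorphism of $U$ does
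not change $\overline\Gamma$. So by Theorem~\ref{thm:lattices} we may
assume that $L\cap U$ is one of $2^{h^2+O(h)}$ lattices. Put
$T=T(L\cap U)$. The translation parts on $U\otimes\R$ form a cocycle
$\overline\Gamma\rightarrow T$, whose class determines $\Gamma$ up to
conjugacy. Since $K$ acts trivially on $T$, inflation and restriction give
\[
|H^1(\overline\Gamma,T)|\leq|H^1(G/B,T)|\,|\Hom(K,T)|
\leq2^{O(n^2\log^3n/y)}\,4^{jh}.
\]
Here we have used Lemma~\ref{lem:short} for the first factor and
Theorem~\ref{thm:centre} for the second.

Multiplying these estimates, the logarithm of the number of isomorphism
classes of groups $\Gamma$ is at most
\[
j^2+2jh+h^2+O(n^2\log^3n/y).
\]
Since $j+h=n$, the theorem follows.
\end{proof}

\end{document}
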